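\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\divi}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}
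\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}

\title[Log Calabi-Yau structure in arbitrary characteristic]{Log Calabi-Yau structure and polarized endomorphisms in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Broustet and Gongyo conjectured that a normal complex projective variety with a polarized endomorphism is of Calabi-Yau type. We prove this statement in every characteristic $p$ and every dimension, with no assumption on the singularities, when the endomorphism is tame, e.g., when its Galois closure has degree prime to $p$. For smooth, or more generally $F$-pure, varieties we show that an int-amplified endomorphism of degree prime to $p$ is enough. For every $p>0$, we also show that the statement fails for (1) endomorphisms of degree prime to $p$ of normal surfaces, and (2) separable endomorphisms of smooth surfaces. The proofs use neither resolution of singularities nor the minimal model program.
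\end{abstract}

\subjclass[2020]{14G17, 14J17, 08A35, 14E22}
\maketitle
\tableofcontents

\section{Introduction}

The ground field $k$ is algebraically closed of arbitrary characteristic $p\ge 0$.

A surjective endomorphism $f$ of a normal projective variety $X$ is {\it $q$-polarized} if $q>1$ is an integer and $f^*H\sim qH$ for an ample Cartier divisor $H$. More generally, it is {\it int-amplified} if $f^*H-H$ is ample for an ample $H$. In both cases $f$ is finite. A pair $(X,B)$, with $B$ an effective $\Q$-divisor, is {\it log Calabi-Yau} if it is log canonical (lc) and $K_X+B\sim_\Q0$. When such a $B$ exists, $X$ is of {\it Calabi-Yau type}. The following is \cite[Conjecture 1.2]{BG17}, posed over $\mathbb C$.

\begin{conjecture}[Broustet--Gongyo]\label{conj:BG}
A normal projective variety with a polarized endomorphism is of Calabi-Yau type.
\end{conjecture}

In characteristic $0$, the case of surfaces is due to Broustet and Gongyo \cite{BG17}, that of smooth rationally connected varieties to Yoshikawa \cite{Y21}, that of smooth threefolds to Meng \cite{M23}, and that of Gorenstein terminal threefolds to Chang and Zhang \cite[Theorem 1.2]{CZ25}. Recently, Yoshikawa \cite[Corollary 1.3]{Y26} treated all varieties which are $\Q$-Gorenstein or of klt type, and allowed $f$ to be int-amplified. These works rely on the minimal model program (MMP) in characteristic $0$.

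For $p>0$ some hypothesis on $f$ is needed, since every projective variety over $\overline{\FF}_p$ has a Frobenius endomorphism. Cascini, Meng and Zhang \cite{CMZ20} showed that $-K_X$ is numerically equivalent to an effective divisor if $X$ is $\Q$-Gorenstein and $f$ is separable and polarized. They also ran an equivariant MMP for mildly singular threefolds when $p>5$ does not divide the degree of the Galois closure of $f$. We use a weaker form of the last condition.

\begin{definition}\label{def:tame}
(1) A finite extension of function fields over $k$ is {\it tame} if it is separable and, in its Galois closure, no valuation trivial on $k$ has an inertia group of order divisible by $p$ (cf.~\cite{KS10}). We call $f$ {\it tame} if $k(X)/f^*k(X)$ is tame.

(2) Let $f$ be separable, with ramification divisor $R_f$, and let $\Delta$ be an effective Weil $\Q$-divisor. As in \cite{Y21,CZ25}, $(X,\Delta)$ is an {\it $f$-pair} if
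$R_\Delta:=\Delta+R_f-f^*\Delta$ is effective. Here $K_X+\Delta$ need not be $\Q$-Cartier, and $\Delta=0$ is always allowed.
\end{definition}

Thus $f$ is tame whenever $p$ does not divide the degree of its Galois closure, and in particular if $p=0$ or $p>\deg f$. Our main result is the following.

\begin{theorem}\label{thm:tame}
Let $f$ be a tame polarized endomorphism of a normal projective variety $X$. Then $X$ is of Calabi-Yau type. More precisely, for every $f$-pair $(X,\Delta)$ there is a $\Q$-divisor $B\ge\Delta$ such that $(X,B)$ is log Calabi-Yau.
\end{theorem}

This removes from \cite[Theorem 1.2]{CZ25} the restrictions on the characteristic, the dimension and the singularities. It also carries \cite[Corollary 1.3]{BH14}, and the polarized case of \cite[Theorem 1.8, Corollary 1.10]{CZ25}, over to positive characteristic.

\begin{corollary}\label{cor:lc}
Let $(X,\Delta)$ be as in Theorem \ref{thm:tame}. If $K_X+\Delta$ is $\Q$-Cartier, then $(X,\Delta)$ is lc. If $R_\Delta=0$, then $(X,\Delta)$ is log Calabi-Yau.
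\end{corollary}

Wild ramification can be allowed if the singularities are mild. Recall that $(X,\Delta)$ is {\it sharply $F$-pure} if, for some $e>0$, the map $\OO_X\to F^e_*\OO_X(\lceil(p^e-1)\Delta\rceil)$ splits locally on $X$. This holds if $X$ is smooth and $\Delta=0$.

\begin{theorem}\label{thm:Fpure}
Suppose $p>0$. Let $f$ be a separable int-amplified endomorphism of a normal projective variety $X$ such that the trace $f_*\OO_X\to\OO_X$ is surjective. Let $(X,\Delta)$ be a sharply $F$-pure $f$-pair. Then $(X,B)$ is log Calabi-Yau for some $B\ge\Delta$.

In particular, a smooth projective variety with an int-amplified endomorphism of degree prime to $p$ is of Calabi-Yau type.
\end{theorem}

Globally $F$-split varieties are of Calabi-Yau type \cite{SS10}, but the varieties above need not be globally $F$-split, as supersingular abelian varieties show.

One would like to assume only that $f$ is separable. This is not possible, and the hypotheses on the singularities and on the trace in Theorem \ref{thm:Fpure} are both needed.

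\begin{theorem}\label{thm:wild}
For every $p>0$, there exist
\begin{enumerate}
\item a normal projective surface with a polarized endomorphism of degree prime to $p$, and
\item a smooth projective surface with a separable polarized endomorphism,
\end{enumerate}
neither of which is of Calabi-Yau type.
\end{theorem}

\begin{remark}
Two questions are not settled here. We do not prove Theorem \ref{thm:tame} for int-amplified $f$, since Proposition \ref{prop:nobranch} needs the polarization. We also do not know whether Theorem \ref{thm:Fpure} holds for lc pairs which are not sharply $F$-pure.
\end{remark}

In place of a log resolution we use the following criterion, which involves no endomorphism. Let $n=\dim X$. A {\it frame} is a tuple $x=(x_1,\dots,x_n)$ of nonzero rational functions such that
\[
\omega_x:=\dlog x_1\wedge\dots\wedge\dlog x_n\ne0 .
\]
Put $B_x:=-\divi(\omega_x)$. A Krull valuation $v$ of $k(X)/k$ can be evaluated on any $\Q$-divisor $D\sim_\Q0$, by the rule $v(\frac1m\divi g)=\frac1mv(g)$.

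\begin{theorem}\label{thm:criterion}
Let $\Delta$ be an effective Weil $\Q$-divisor on a normal projective variety $X$. Suppose that for every Krull valuation $v$ of $k(X)/k$ there are a frame $x$ and a $\Q$-divisor $B\ge\Delta$ with
\begin{equation}\label{eq:good}
K_X+B\sim_\Q0\quad\text{and}\quad v(B_x-B)\ge0 .
\end{equation}
Then $(X,B)$ is log Calabi-Yau for some $B\ge\Delta$.
\end{theorem}

It thus suffices to treat one valuation at a time, but valuations of higher rank must be included. In the tame case, the valuations violating \eqref{eq:good} give rise to a compact space which is stable under taking preimages. We choose preimages at random. A volume estimate shows that almost surely there is no branching at the relevant ranks, and this leads to a contradiction. In the $F$-pure case, the frames come from local Frobenius splittings.

Several ideas are borrowed. The normalized pushforward of divisors, averaging over the preimages of a valuation, and the use of volumes to show that a valuation has only one preimage all appear, for real valuations in characteristic $0$, in \cite{Y26}. Our invariant $S$ is a variant of the expected vanishing order in \cite{BJ20}. Logarithmic differentials of valuation rings and their relation with log discrepancies are studied in \cite{GR03,Te16}. Averaging general members of a linear system, in place of Bertini's theorem, is as in \cite{T17}. Descent of Frobenius splittings along a surjective trace goes back to \cite{ST14}.

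Section \ref{sec:prelim} collects preliminaries. Theorem \ref{thm:criterion}, Theorem \ref{thm:tame} with Corollary \ref{cor:lc}, Theorem \ref{thm:Fpure} and Theorem \ref{thm:wild} are proved in Sections \ref{sec:criterion}, \ref{sec:tame}, \ref{sec:Fpure} and \ref{sec:wild}, in this order.

\section{Preliminaries}\label{sec:prelim}

\begin{convention}\label{conv}
Let $X$ be a normal projective variety of dimension $n\ge1$, and $K=k(X)$.
\begin{enumerate}
\item A {\it divisor} is a Weil $\Q$-divisor. It is {\it principal} if it is $\sim_\Q0$. If $K_X+B$ is $\Q$-Cartier, $A(E,B)$ is the log discrepancy of a prime divisor $E$ on a normal birational model over $X$. A pair $(X,B)$ is lc if $A(E,B)\ge0$ for all such $E$.
\item We fix a very ample divisor $H$ whose section ring is generated in degree one, and put $V_m=H^0(X,mH)$.
\item For a divisor $D$ with positive and negative parts $D_+$, $D_-$, we let $\|D\|$ be the infimum of the $c\in\Q$ such that $cH-D_+-D_-$ is $\Q$-linearly equivalent to an effective divisor. This is finite, homogeneous and subadditive.
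\item An endomorphism $f$ of $X$ is always separable and int-amplified, of degree $d$. We choose $H$ so that $f^*H-\rho H$ is ample for some rational $\rho>1$, and so that $f^*H\sim qH$ if $f$ is $q$-polarized. Put $P=\frac1df_*$, so $Pf^*D=D$.
\item A {\it valuation} is a Krull valuation trivial on $k$, with values in a totally ordered $\Q$-vector space. The trivial valuation is allowed. The set of valuation rings $\OO_v$ of $K$ is closed in $\{0,1\}^K$. We give it the induced compact topology, in which every condition $v(g)\ge0$ is open and closed.
\end{enumerate}
\end{convention}

\subsection{Divisor classes}

\begin{lemma}\label{lem:classes}
The map $f^*$ is bijective on $\Cl(X)_\Q$, with inverse $P$. Let $D$ be a divisor.
\begin{enumerate}
\item $\|P^ND\|\le\rho^{-N}\|D\|$ for all $N\ge0$.
\item The classes $[P^ND]$ span a finite-dimensional subspace of $\Cl(X)_\Q$, in which they tend to $0$.
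\end{enumerate}
\end{lemma}

\begin{proof}
The operator $P$ preserves effectivity and $\sim_\Q$, and $H-\rho PH=P(f^*H-\rho H)$. This gives (1).

Let $\Cl^0\subseteq\Cl(X)$ consist of the classes algebraically equivalent to zero, and let $\alpha\colon X\dashrightarrow Y$ be the universal rational map to an abelian variety. By Weil's theorem, $\Cl^0=\alpha^*\Pic^0(Y)$; see \cite[Chapter VI, \S1]{L59}. Up to a translation, $\alpha\circ f=g\circ\alpha$ for an isogeny $g$ of $Y$. So $f^*$ is bijective on $\Cl^0_\Q$.

Put $\mathrm N=(\Cl(X)/\Cl^0)_\Q$. Take a generically finite surjection $\pi\colon X'\to X$ with $X'$ smooth and projective \cite{dJ96}. Then $\pi_*\colon\mathrm{NS}(X')_\Q\to\mathrm N$ is onto, so $\mathrm N$ is finite-dimensional. Since $Pf^*=\mathrm{id}$, the map $f^*$ is bijective on $\mathrm N$, and hence on $\Cl(X)_\Q$.

Suppose $G,G_1\ge0$ and $G+G_1\sim_\Q cH$. Let $G'$ be the pullback of $G$ over the locus where $\pi$ is finite, closed up in $X'$. Then $0\le G'\le\pi^*(G+G_1)$ and $\pi_*G'=(\deg\pi)G$. Thus the class of $G'$ in $\mathrm{NS}(X')_\Q$ is $O(c)$, and so is the class of $G$ in $\mathrm N$. By (1), $P^N\to0$ on $\mathrm N$.

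Let $L$ be ample on $Y$. The rational quadratic form $\psi\mapsto(\alpha^*\psi^*L)\cdot H^{n-1}$ on $\operatorname{End}(Y)_\Q$ is positive definite, because $\alpha(X)$ generates $Y$. Its value at $g^{-N}$ is $(P^N\alpha^*L)\cdot H^{n-1}$, which tends to $0$. Hence $g^{-N}\to0$. It follows that on each of $\Cl^0_\Q$ and $\mathrm N$, and therefore on $\Cl(X)_\Q$, the operator $P$ is killed by a rational polynomial whose roots have modulus $<1$. This proves (2).
\end{proof}

\subsection{Frames}
A frame $x$ is a separating transcendence basis of $K/k$. The form $\omega_x$ has at most a simple pole along any prime divisor $E$ over $X$. So
\begin{equation}\label{eq:frame}
A(E,B_x)=1+\ord_E(\omega_x)\ge0 .
\end{equation}
For a valuation $v$ and $0\ne g\in k[x]$, let $v_x(g)$ be the least value of $v$ on the monomials occurring in $g$. The next lemma is an inequality of Izumi type.

\begin{lemma}\label{lem:izumi}
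Let $v$ be a valuation and $x$ a frame. Suppose that $\lambda\ge0$ and $v(\omega_y/\omega_x)\ge-\lambda$ for all frames $y$. Then every nonzero $g\in k[x]$ of degree at most $m$ satisfies
\[
0\le v(g)-v_x(g)\le n\max\{1,p\}\,m\lambda .
\]
\end{lemma}

\begin{proof}
Put $\theta_j=x_j\,\partial/\partial x_j$. If $\theta_jh\ne0$, then replacing $x_j$ by $h$ gives a frame $y$ with $\omega_y/\omega_x=\theta_jh/h$. Hence $v((\theta_j-a)h)\ge v(h)-\lambda$ for all $h\in K$ and $a\in k$.

If $p=0$, each monomial of $g$ is obtained from $g$, up to a nonzero scalar, by applying $nm$ operators $\theta_j-a$. This proves the lemma in that case.

If $p>0$, write $g=\sum_Ix^Ig_I^p$, where $I\in\{0,\dots,p-1\}^n$ and $g_I\in k[x]$. Each summand is obtained, up to a nonzero scalar, by applying $n(p-1)$ such operators. So $v(x^Ig_I^p)\ge v(g)-n(p-1)\lambda$. By induction on $e$, we get $v_x(g)\ge v(g)-n(p^e-1)\lambda$ whenever $\deg g<p^e$. Take the least $e$ with $m<p^e$.
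\end{proof}

\subsection{Tame extensions}
In a tame extension every valuation has ramification index not divisible by $p$, separable residue extension and no defect. The inertia groups in the Galois closure are abelian. See \cite[Chapter 5]{EP05}.

\begin{lemma}\label{lem:tame}
Let $L/F$ be tame, and $w$ a valuation of $L$.
\begin{enumerate}
\item For $h\in L^*$, we have $\dlog h\in\sum_{g\in F^*}\OO_w\dlog g$.
\item Suppose $w$ is the only extension of $w|_F$. Then $L/F$ has a basis $(b_j)$ whose dual basis $(b_j^*)$ for the trace satisfies $w(b_jb_j^*)\ge0$ for all $j$. Every such basis is orthogonal, i.e., $w(\sum a_jb_j)=\min w(a_jb_j)$ for $a_j\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) (cf.~\cite[\S6.3]{GR03}) Extensions of valuation rings are faithfully flat, so we may assume that $L/F$ is Galois. Let $I$ be the inertia group of $w$. The ring $\OO_w\cap L^I$ is essentially \'etale over $\OO_w\cap F$ \cite[Chapitre X]{R70}, with the same value group. This gives the assertion for $h\in L^I$. In general, write $h=\sum h_\chi$ as a sum of nonzero eigenvectors for distinct characters of $I$. Each $h_\chi$ is a $k$-linear combination of $I$-conjugates of $h$, so $h_\chi/h\in\OO_w$. Now $h_\chi^{|I|}\in L^I$ and
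\[
\dlog h=\frac1{|I|}\sum\frac{h_\chi}{h}\dlog\bigl(h_\chi^{|I|}\bigr).
\]

(2) As there is no defect, the products of representatives for the cosets of the value group with lifts of a basis of the residue extension form an orthogonal basis $(b_j)$. On $\OO_w$, the trace reduces to the ramification index times the trace of the residue extension. So $w(\tr z)=0$ for some $z\in\OO_w$. The coefficient of $b_j$ in $z/b_j^*$ is $\tr z$. Hence $w(b_j)\ge w(z/b_j^*)$, and $w(b_jb_j^*)\ge0$.

Conversely, uniqueness of $w$ gives $w(\tr h)\ge w(h)$ for all $h$. So if $w(b_jb_j^*)\ge0$, every term of $h=\sum\tr(b_j^*h)b_j$ has value at least $w(h)$.
\end{proof}

\section{A valuative criterion; Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

We first prove the criterion, and then put it in a form suited to endomorphisms.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By compactness, finitely many divisors $B_1,\dots,B_a$ and a finite set $\Xi$ of frames suffice in \eqref{eq:good} for all $v$. Write $m(B_j-B_1)=\divi g_j$ with $m>0$. For general $t\in k^a$, put
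\[
g_t=\sum t_jg_j,\qquad B(t)=B_1+\tfrac1m\divi g_t\ge\Delta .
\]
For a prime divisor $E$ over $X$, put $e_t(E)=\ord_E(g_t)-\min_j\ord_E(g_j)\ge0$.

\begin{claim}\label{claim}
There is a constant $C$ such that, for general $t$, we have $e_t(E)\le C\,A(E,B_x)$ for all $E$ and all $x\in\Xi$.
\end{claim}

Assume the claim. Take general $t^1,\dots,t^N\in k^a$, any $a$ of which are linearly independent, and let $B$ be the average of the $B(t^l)$. Then $B\ge\Delta$ and $K_X+B\sim_\Q0$. Given $E$, choose $x\in\Xi$ and $j$ with $\ord_E(B_x-B_j)\ge0$. Then
\[
A(E,B(t))=A(E,B_x)+\ord_E(B_x-B(t))\ge A(E,B_x)-\tfrac1me_t(E).
\]
The $t$ with $e_t(E)>0$ lie in a proper linear subspace of $k^a$, which contains at most $a-1$ of the $t^l$. So $A(E,B)\ge(1-\frac{aC}{mN})A(E,B_x)$. By \eqref{eq:frame}, $(X,B)$ is lc if $N\ge aC$.

It remains to prove Claim \ref{claim}, for one frame $x$. Write the norm of $g_t$ for $K/k(x)$ as $Q_t/Q$, where $Q_t=\sum_\beta Q_\beta t^\beta$ and $Q,Q_\beta\in k[x]$. For general $t$, every monomial occurring in some $Q_\beta$ occurs in $Q_t$. Fix such a $t$, let $v=\ord_E$, and extend $v$ to an algebraic closure of $K$. The norm is the product of the linear forms $\sum t_j\tau(g_j)$, where $\tau$ runs over the embeddings of $K$ over $k(x)$. By the Gauss lemma,
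\[
v(Q_t)-\min_\beta v(Q_\beta)=\sum_\tau\bigl(v(\tau g_t)-\min_jv(\tau g_j)\bigr)\ge e_t(E).
\]
Since $v(Q_\beta)\ge v_x(Q_t)$, we get $e_t(E)\le v(Q_t)-v_x(Q_t)$. By \eqref{eq:frame}, Lemma \ref{lem:izumi} applies with $\lambda=A(E,B_x)$. As $\deg Q_t$ is bounded, the claim follows.
\end{proof}

For the rest of this section, $(X,\Delta)$ is an $f$-pair. Let $\Lambda\subseteq\Cl(X)_\Q$ be the span of the classes $[P^N(K_X+\Delta)]$, $N\ge0$. By Lemma \ref{lem:classes}, $\Lambda$ is finite-dimensional and stable under $P$ and $f^*$. Let $\DD$ be the space of divisors whose class lies in $\Lambda$. It contains $R_\Delta$, and the divisor
\[
D_x:=\Delta-B_x=\Delta+\divi(\omega_x)
\]
for every frame $x$. For two frames $x,y$, we have
\begin{equation}\label{eq:ram}
\divi(\omega_y/f^*\omega_x)=D_y-f^*D_x-R_\Delta .
\end{equation}

\begin{definition}
A {\it weight} is a linear surjection $u\colon\DD\to\Gamma$ onto a totally ordered $\Q$-vector space such that $g\mapsto u(\divi g)$ is a valuation of $K$. We denote this valuation by $u$ too. The weight is {\it positive} if $u(D)\ge0$ for all effective $D\in\DD$. It is {\it bad} if it is positive and $u(D_x)>0$ for all frames $x$.

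We have $\dim\Gamma\le n+\dim\Lambda$. Write $\Gamma=\Gamma_1\supsetneq\Gamma_2\supsetneq\cdots$ for the convex subspaces of $\Gamma$, continued by zeros, and write $\Gamma_i(u)$ if necessary. For $\Gamma_i\ne0$, a {\it functional of level $i$} is a $\Q$-linear map $\ell\colon\Gamma\to\R$ which kills $\Gamma_{i+1}$ and induces an embedding of ordered groups $\Gamma_i/\Gamma_{i+1}\hookrightarrow\R$. Such maps exist, and they preserve the order on $\Gamma_i$.
\end{definition}

\begin{lemma}\label{lem:bad}
If there is no bad weight, then $(X,\Delta)$ satisfies the hypothesis of Theorem \ref{thm:criterion}.
\end{lemma}

\begin{proof}
Suppose \eqref{eq:good} has no solution for a valuation $v$ with values in $\Gamma'$. Let $W$ be the quotient of $\DD\oplus\Gamma'$ which identifies each principal divisor $D$ with $v(D)$. Let $\mathcal C\subseteq W$ be the convex cone generated by the effective divisors, the $D_x$, and $\Gamma'_{\ge0}$.

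No $D_x$ lies in $-\mathcal C$. Otherwise there are an effective $D$ and a convex combination $\sum t_jD_{x^j}$ such that $D+\sum t_jD_{x^j}$ is principal and has value $\le0$ under $v$. Then $B=\Delta+D$ and one of the frames $x^j$ solve \eqref{eq:good}.

By Zorn's lemma, the partial order defined by $\mathcal C$ on $W/(\mathcal C\cap-\mathcal C)$ extends to a total order of $\Q$-vector spaces. The map from $\DD$ onto its image in this space is a bad weight.
\end{proof}

Let $u$ be a weight. Extend its valuation to a valuation $\bar u$ of $\overline K$. Let $\tau_1,\dots,\tau_d\colon K\to\overline K$ be the embeddings with $\tau_j\circ f^*=\mathrm{id}$. Each $D\in\DD$ can be written as $f^*PD+\frac1m\divi g$. Put
\[
w_j(D)=u(PD)+\tfrac1m\bar u(\tau_jg).
\]
Then $w_j$ is a weight with the same $\Gamma$, its valuation is $\bar u\circ\tau_j$, and $w_j\circ f^*=u$. We call $w_1,\dots,w_d$, counted with multiplicity, the {\it preimages} of $u$. They do not depend on $\bar u$, and they account for all extensions of the valuation. Repeating this $N$ times gives the $d^N$ preimages for $f^N$.

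\begin{lemma}\label{lem:preimage}
Let $D\in\DD$, and let $w$ run over the $f^N$-preimages of $u$.
\begin{enumerate}
\item The mean of the $w(D)$ is $u(P^ND)$.
\item Suppose $D\ge(f^N)^*G$ for a divisor $G$. Then $\min_ww(D)=u(D')$ for some $D'\sim_\Q P^ND$ with $D'\ge G$.
\item If $u$ is positive, so is each $w$. If $u$ is bad and $f$ is tame, each $w$ is bad.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to treat $N=1$. After scaling, $D=f^*PD+\divi g$. Let $c_a$ be the $a$-th elementary symmetric function of the $\tau_jg$. Since $P\divi g=0$, the norm $c_d$ is constant, which gives (1). In (2) we have $\divi g\ge f^*(G-PD)$, so $\divi c_a\ge a(G-PD)$ if $c_a\neq0$. Also $\min_j\bar u(\tau_jg)=\frac1au(c_a)$ for some $a\ge1$. Take $D'=PD+\frac1a\divi c_a$.

The first part of (3) is (2) with $G=0$. Suppose that $u$ is bad and $f$ is tame, and let $y$ be a frame. By Lemma \ref{lem:tame}(1), $\omega_y$ is an $\OO_w$-linear combination of forms $f^*\omega_x$. So $w(\omega_y/f^*\omega_x)\ge0$ for some frame $x$. Now \eqref{eq:ram} gives $w(D_y)\ge u(D_x)+w(R_\Delta)>0$.
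\end{proof}

\begin{lemma}\label{lem:bounded}
Let $u$ be a bad weight such that $u(D_x)\in\Gamma_i$ for some frame $x$. Let $\ell$ be a functional of level $i$.
\begin{enumerate}
\item There is a constant $C$ with $|\ell u(D)|\le C\|D\|$ for all principal $D$.
\item If $G_N\in\DD$, $\|G_N\|\to0$ and $[G_N]\to0$ in $\Lambda$, then $\ell u(G_N)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For every frame $y$ we have $u(\omega_y/\omega_x)=u(D_y)-u(D_x)>-u(D_x)$. By Lemma \ref{lem:izumi}, $|\ell u(g)|=O(\deg g)$ for $0\ne g\in k[x]$.

Fix $0\ne s_0\in V_1$, and let $0\ne s\in V_m$. Then $h=s/s_0^m$ is a polynomial of degree $\le m$ in finitely many fixed elements of $K$. So the coefficients $c_a$ of its characteristic polynomial over $k(x)$ have polar divisors of degree $O(m)$ on $\PP^n$. Hence $|\ell u(c_a)|=O(m)$ if $c_a\ne0$. Two nonzero terms of the equation $\sum c_ah^a=0$ have the same value, and thus $|\ell u(h)|=O(m)$.

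Finally, if $D$ is principal and $\|D\|<c\in\Q$, then $aD=\divi(s/s')$ for some $a>0$ and $s,s'\in V_{ac}$. This proves (1).

(2) Fix divisors representing a basis of $\Lambda$. Subtracting from $G_N$ a combination of them with coefficients tending to $0$, we make it principal. Then apply (1).
\end{proof}

\section{Tame endomorphisms; Proofs of Theorem \ref{thm:tame} and Corollary \ref{cor:lc}}\label{sec:tame}

In this section, {\it $f$ is tame and $q$-polarized, and $(X,\Delta)$ is an $f$-pair}. Thus $d=q^n$, and we have pullback maps $\phi\colon V_m\to V_{qm}$. We first show that, in the absence of branching, frames of bounded degree can be pushed forward.

\begin{lemma}\label{lem:frames}
There is an integer $c>0$ with the following property. Let $\mathcal F$ be the set of frames whose entries are quotients of elements of $V_{2c}$. Let $w$ be a valuation of $K$ which is the only extension of $w|_{f^*K}$. Then for every $y\in\mathcal F$ there is an $x\in\mathcal F$ with $w(\omega_y/f^*\omega_x)\ge0$.
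\end{lemma}

\begin{proof}
A valuation $w$ fails to be the only extension if and only if, for some $g\in\OO_w$, a coefficient of the characteristic polynomial of $g$ over $f^*K$ is not in $\OO_w$. So the valuations in the lemma form a compact set.

For each of them, take a basis $(b_j)$ as in Lemma \ref{lem:tame}(2), and express each $\dlog b_j$ as an $\OO_w$-linear combination of forms $f^*\dlog a$ by Lemma \ref{lem:tame}(1). The same data work for all valuations near $w$. Hence finitely many bases and finitely many functions $a$ suffice for all $w$. Choose $c$ and $G\in|cH|$ such that $\divi b_j^*\ge-f^*G$ for all these bases, and all these $a$ lie in the set $\mathcal W$ of quotients of nonzero elements of $V_{2c}$.

Fix $0\ne s_0\in V_c$. For $0\ne s\in V_{qc}$, put $g=s/\phi(s_0)$, and write $g=\sum b_jf^*g_j$ in a basis which works for $w$, omitting zero terms. As $g_j$ is the trace of $b_j^*g$, we have $\divi g_j\ge-G-\divi s_0$. So $g_j\in\mathcal W$. By orthogonality,
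\[
\dlog g=\sum_j\frac{b_jf^*g_j}{g}\,(\dlog b_j+f^*\dlog g_j)\in\sum_{a\in\mathcal W}\OO_w\,f^*\dlog a .
\]
Since $qc\ge2c$, each element of $\mathcal W$ is a quotient of two such $g$. Thus $\omega_y$ is an $\OO_w$-linear combination of forms $f^*\omega_x$ with $x\in\mathcal F$, and the lemma follows.
\end{proof}

Until the proof of Theorem \ref{thm:tame}, assume that {\it $k$ is countable and bad weights exist}. Let $\Omega$ be the set of bad weights up to isomorphism of $\Gamma$. Sending $u$ to $\{D\mid u(D)\ge0\}$ identifies $\Omega$ with a closed subset of $\{0,1\}^{\DD}$. So $\Omega$ is compact and metrizable. Each condition $u(D)\in\Gamma_i(u)$ is Borel, since it can be expressed through countably many inequalities between values of $u$.

By Lemma \ref{lem:preimage}(3), we obtain a Markov chain $u_0,u_1,\dots$ on $\Omega$ by choosing $u_{N+1}$ uniformly among the $d$ preimages of $u_N$. Write $\Pr_u$ for its law when $u_0=u$.

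\begin{lemma}\label{lem:measure}
This Markov chain has a stationary probability measure $\mu$.
\end{lemma}

\begin{proof}
The pairs $(u,\bar u)$ with $u\in\Omega$ form a compact space which maps continuously onto $\Omega$. For $g\in K^*$, the value $\bar u(\tau_jg)$ is one of the finitely many expressions $u(c_a/c_b)/(b-a)$, where $\sum c_aT^a$ is the characteristic polynomial of $g$. Each of these equalities is an open condition on $\bar u$. Hence each $w_j$ is a continuous function of $(u,\bar u)$. It follows that the transition operator preserves continuous functions on $\Omega$. So any weak limit point of the Ces\`aro means of the laws of the $u_N$ is stationary.
\end{proof}

Below, ``almost every'' refers to $\mu$. By stationarity, a property of almost every weight also holds for all iterated preimages of almost every weight. The following is the main step.

\begin{proposition}\label{prop:nobranch}
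Let $i\ge1$. Suppose that almost every $u$ has a frame $x$ with $u(D_x)\in\Gamma_i(u)$. Then, for almost every $u$ and all $N$, the $f^N$-preimages of $u$ are congruent to each other modulo $\Gamma_{i+1}(u)$.
\end{proposition}

\begin{proof}
The conclusion says that the valuation $u \bmod\Gamma_{i+1}$ has only one extension along $f^N$. By the remark above, it is enough to prove it for $N=1$. By induction on $i$, we may assume that it holds modulo $\Gamma_i$ for all $N$; for $i=1$ this is trivial. Let $\Omega_0$ be a Borel set of full measure, stable under taking preimages, on which this and the hypothesis hold.

For a weight $w$ and $0\ne s\in V_m$, put $w(s)=w(s/s_0^m)$, where $s_0\in V_1$ does not vanish at the center of $w$. If $w$ is a preimage of $v$, then $w(\phi s)=v(s)$. By Lemma \ref{lem:bounded},
\begin{equation}\label{eq:linear}
|\ell w(s)|=O(m)\qquad(0\neq s\in V_m)
\end{equation}
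for each $w\in\Omega_0$ and each functional $\ell$ of level $i$. The same bound holds for each functional vanishing on $\Gamma_i$, since it is a difference of two functionals of level $i$. Suppose that the proposition is false.

\textbf{Step 1.} {\it We find a set $U$ on which the branching is uniform.}
Suppose $v\in\Omega_0$ has two preimages which are not congruent modulo $\Gamma_{i+1}$. We can name them $w,w'$ and choose a section $b$ so that $w(b)-w'(b)$ is a positive element of $\Gamma_i\setminus\Gamma_{i+1}$. It equals $w(Z_0)$ for a principal divisor $Z_0$. Choose principal divisors $Z_1,\dots,Z_r$ whose values form a basis for the values of $w$ on principal divisors modulo $\Gamma_i$. By \eqref{eq:linear} for $w$ and $w'$, the following hold for some integer $C$.
\begin{enumerate}
\item[(a)] $0<w(Z_0)\in\Gamma_i\setminus\Gamma_{i+1}$, and $w(Z_1),\dots,w(Z_r)$ are linearly independent modulo $\Gamma_i$.
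\item[(b)] For all $m$ and $0\ne s\in V_m$, there are $a_1,\dots,a_r\in\Q$ with $|a_j|\le Cm$ and $|w(s)-\sum_{j\ge1} a_jw(Z_j)|\le Cm\,w(Z_0)$.
\item[(c)] Some preimage $w'$ of $w\circ f^*$ satisfies $w(b)-w'(b)=w(Z_0)$, and $w(s)-w'(s)\ge-Cm\,w(Z_0)$ for all $m$ and $0\ne s\in V_m$.
\end{enumerate}
For fixed data $(b,Z_0,\dots,Z_r,C)$, let $U$ be the set of $w\in\Omega_0$ satisfying (a)--(c). It is Borel; note that (c) is a closed condition, by compactness of the space of valuations of $\overline K$. There are only countably many choices of data, and a set of $v$ of positive measure has a preimage in one of the sets $U$. By stationarity, we can fix the data so that $\mu(U)>0$.

By Poincar\'e recurrence, for almost every $u\in U$ the chain starting at $u$ almost surely visits $U$ infinitely often. By Khintchine's recurrence theorem, $\limsup_N\int_U\Pr_u(u_N\in U)\,d\mu\ge\mu(U)^2$. Using Fatou's lemma, we can therefore fix such a $u\in U$ with
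\begin{equation}\label{eq:return}
\limsup\nolimits_N\Pr\nolimits_u(u_N\in U)>0 .
\end{equation}
All iterated preimages of $u$ take values in the same space $\Gamma$. Fix a functional $\ell$ of level $i$ on it.

\textbf{Step 2.} {\it Branching increases the mean vanishing order.}
Let $\nu$ be a $\Gamma$-valued filtration of a finite-dimensional $k$-vector space $V$. Put $J(\nu,V)=\sum\ell\nu(s_j)$, where $(s_j)$ is a basis adapted to $\nu$. Two filtrations have a common adapted basis. So $J(\nu,V)\ge J(\nu',V)$ if $\nu-\nu'$ takes nonnegative values in $\Gamma_i$. For an iterated preimage $v$ of $u$, put
\[
S(v)=\limsup_{a\to\infty}\ q^{-a(n+1)}J(v,V_{q^a}),
\]
which is finite by \eqref{eq:linear}. We claim that there is an $\eta>0$ such that, for every such $v$ and every preimage $w$ of $v$,
\begin{equation}\label{eq:gain}
S(w)\ge q^{-1}S(v)+\eta\,\mathbf 1_U(w)\,\ell w(Z_0).
\end{equation}

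Let $\nu(s)$ be the minimum of the values of $s$ under the preimages of $v$. Apply Lemma \ref{lem:tame}(2) to the valuation $w \bmod\Gamma_i$, and clear denominators. For some $c'$, we get $\beta_1,\dots,\beta_d\in V_{qc'}$ such that the sum $V'=\sum\beta_j\phi(V_{m-c'})\subseteq V_{qm}$ is direct and
\[
\nu\Bigl(\sum\beta_j\phi(s_j)\Bigr)-\min_j\bigl(\nu(\beta_j)+v(s_j)\bigr)
\]
is always a nonnegative element of $\Gamma_i$. Hence $J(\nu,V')\ge d\,J(v,V_{m-c'})-O(m^n)$. As $d=q^n$, the codimension of $V'$ in $V_{qm}$ is $O(m^{n-1})$, and so is that of $V_{m-c'}$ in $V_m$. By \eqref{eq:linear},
\begin{equation}\label{eq:J}
J(w,V_{qm})\ge J(\nu,V_{qm})\ge q^nJ(v,V_m)-O(m^n).
\end{equation}
This proves \eqref{eq:gain} if $w\notin U$.

Let $w\in U$, and say $b\in V_{m_0}$. Fix $\epsilon>0$ with $(1-\epsilon)/m_0>C\epsilon$. For large $m$, put $a=\lfloor(1-\epsilon)m/m_0\rfloor$ and $V''=b^aV_{m-am_0}\subseteq V_m$. By (c), there is a rational $\eta_1>0$, independent of $w$ and $m$, such that $\dim V''\ge\eta_1m^n$ and
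\[
w(s)-\nu(s)\ge w(s)-w'(s)\ge\gamma:=\eta_1m\,w(Z_0)\qquad(0\ne s\in V'').
\]
Take a basis $(s_j)$ of $V_m$ adapted to both $w$ and $\nu$. Every nonzero element $s$ in the span of the $s_j$ with $w(s_j)-\nu(s_j)<\gamma$ satisfies $w(s)-\nu(s)<\gamma$. So this span meets $V''$ trivially, and $w(s_j)-\nu(s_j)\ge\gamma$ for at least $\dim V''$ indices $j$. Therefore
\[
J(w,V_m)\ge J(\nu,V_m)+\eta_1^2m^{n+1}\ell w(Z_0).
\]
Together with the second inequality of \eqref{eq:J}, this gives \eqref{eq:gain}.

\textbf{Step 3.} {\it We have $q^NS(u_N)\to\infty$ almost surely for $\Pr_u$.}
Write $Z_0=\frac1a\divi(s/s')$ with $a\ge1$ and $s,s'\in V_{m_1}$. Suppose $u_N\in U$, and apply (b) to $\phi^Ns$ and $\phi^Ns'$. The difference of their values is $a\,u(Z_0)\in\Gamma_i$. So by (a) the coefficients $a_j$ are the same for both, and
\[
u(Z_0)\le2Cm_1q^Nu_N(Z_0).
\]
By \eqref{eq:gain}, the sequence $q^NS(u_N)$ is thus nondecreasing, and it grows by at least $\eta\,\ell u(Z_0)/(2Cm_1)>0$ at each visit to $U$. There are almost surely infinitely many visits.

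\textbf{Step 4.} {\it An upper bound for $S(u_N)$.}
Let $0\ne s\in V_m$, and take $H_0\in|H|$ not containing the center of $u$. The divisor $\divi s-mq^{-N}(f^N)^*H_0$ is principal, and its value under any $f^N$-preimage $w$ of $u$ is $w(s)$. By Lemma \ref{lem:preimage}, the mean and the minimum of the $w(s)$ are both of the form $u(G)$, with $G$ principal and $G\ge-mq^{-N}H_0$. Such a $G$ has $\|G\|\le2mq^{-N}$, so $|\ell u(G)|=O(q^{-N})$ by Lemma \ref{lem:bounded}. Each $w(s)$ exceeds the minimum by a nonnegative element of $\Gamma_i$, on which $\ell$ is nonnegative. Hence the expectation of $|\ell u_N(s)|$ is $O(q^{-N})$.

It follows that the expectation of $Y_N:=q^N\sum_{j=0}^r|\ell u_N(Z_j)|$ is bounded. By (b), there is a constant $C_1$ with $q^NS(u_N)\le C_1Y_N$ whenever $u_N\in U$. By Markov's inequality and \eqref{eq:return}, there is a constant $C_2$ with
\[
\limsup\nolimits_N\Pr\nolimits_u\bigl(q^NS(u_N)\le C_2\bigr)>0 .
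\]
This contradicts Step 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
We check the hypothesis of Theorem \ref{thm:criterion}. The data $X,\Delta,f,H$, the Galois closure of $f$ and its group action are defined over a countable algebraically closed subfield $k_0$. The model of $f$ over $k_0$ is tame. Indeed, a valuation $v$ of its Galois closure $L_0$ extends to $L_0\otimes_{k_0}k$ by $\sum y_j\otimes e_j\mapsto\min v(y_j)$, where $(e_j)$ is a $k_0$-basis of $k$, and the inertia group does not change. The hypothesis of Theorem \ref{thm:criterion} over $k_0$ implies it over $k$, by restricting valuations. So we may assume that $k$ is countable. By Lemma \ref{lem:bad}, it suffices to derive a contradiction from $\Omega\ne\emptyset$.

Let $\mathcal F$ be as in Lemma \ref{lem:frames}; it is nonempty since $H$ is very ample. For $x\in\mathcal F$, the form $\omega_x$ is the quotient of a form and a function, each lying in a fixed finite-dimensional $k$-vector space. So for $u\in\Omega$ the $u(D_x)$ take finitely many values, and we can put
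\[
\delta(u)=\min_{x\in\mathcal F}u(D_x)>0 .
\]
Let $i$ be the largest integer such that $\delta(u)\in\Gamma_i(u)$ for almost every $u$. As $\mathcal F$ is countable, there is an $x\in\mathcal F$ for which
\[
U'=\{u\in\Omega\mid\delta(u)=u(D_x)\in\Gamma_i(u)\setminus\Gamma_{i+1}(u)\}
\]
has positive measure. By Poincar\'e recurrence, there is a path $u=u_0,u_1,\dots$ of the chain which starts in $U'$, visits $U'$ infinitely often, and consists of weights satisfying the conclusion of Proposition \ref{prop:nobranch}. Let $\ell$ be a functional of level $i$.

Apply Lemma \ref{lem:frames} to the valuation $u_{N+1}\bmod\Gamma_{i+1}$. By \eqref{eq:ram} and $u_{N+1}(R_\Delta)\ge0$, we get $\delta(u_{N+1})\ge\delta(u_N)$ in $\Gamma/\Gamma_{i+1}$. Thus
\[
\ell u_N(D_x)\ge\ell\delta(u)>0\qquad\text{whenever }u_N\in U'.
\]
On the other hand, the $f^N$-preimages of $u$ are congruent modulo $\Gamma_{i+1}$. So Lemma \ref{lem:preimage}(1) gives $\ell u_N(D_x)=\ell u(P^ND_x)$. This tends to $0$ by Lemmas \ref{lem:classes} and \ref{lem:bounded}, a contradiction.
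\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lc}]
Take $B\ge\Delta$ from Theorem \ref{thm:tame}. The first assertion is immediate. If $R_\Delta=0$, the class of $K_X+\Delta$ is fixed by $P$, so it is zero by Lemma \ref{lem:classes}. Then $B-\Delta$ is effective and principal, and $B=\Delta$.
\end{proof}

\section{$F$-pure pairs; Proof of Theorem \ref{thm:Fpure}}\label{sec:Fpure}

In this section, {\it $f$ and $(X,\Delta)$ are as in Theorem \ref{thm:Fpure}}. Preimages of bad weights are no longer known to be bad, so we argue differently.

Let $e$ be as in the definition of sharp $F$-purity, and put $r=p^e-1$. Let $\omega_K$ be the space of rational $n$-forms and $\mathsf C$ the Cartier operator on it. For $\sigma\in\omega_K^{-r}$, define $\varepsilon(\sigma)\in K$ by
\[
\mathsf C^e(\sigma\,\omega^{p^e})=\varepsilon(\sigma)\,\omega\qquad(0\ne\omega\in\omega_K).
\]
This does not depend on $\omega$. For $\sigma\ne0$, put $G_\sigma=\frac1r\divi\sigma-\Delta\in\DD$. Let $\mathcal M\subseteq\omega_K^{-r}$ be the coherent sheaf defined locally by $G_\sigma\ge0$. By duality, $F^e_*\mathcal M$ is the sheaf of maps $F^e_*\OO_X(\lceil r\Delta\rceil)\to\OO_X$, and $\varepsilon$ is evaluation at $1$. So sharp $F$-purity says that $\varepsilon(\mathcal M)=\OO_X$.

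Let $\tr\colon K\to K$ be the trace along $f$, and define $T\colon\omega_K^{-r}\to\omega_K^{-r}$ by $T(g\,f^*\sigma)=\tr(g)\,\sigma$. We have
\begin{equation}\label{eq:Gsigma}
G_{gf^*\sigma}=\tfrac1r\divi g+f^*G_\sigma-R_\Delta .
\end{equation}

\begin{lemma}\label{lem:stable}
There is a coherent subsheaf $\mathcal N\subseteq\mathcal M$ such that $T(f_*\mathcal N)=\mathcal N$, $\varepsilon(\mathcal N)=\OO_X$, and $\mathcal N((n+1)H)$ is globally generated.
\end{lemma}

\begin{proof}
If $gf^*\sigma$ is a local section of $f_*\mathcal M$, then $\divi g\ge-rf^*G_\sigma$ there by \eqref{eq:Gsigma}. So $\tr(g)\sigma$ is a local section of $\mathcal M$. Hence the sheaves $\mathcal M_N=T^N(f^N_*\mathcal M)$ form a decreasing chain, with $\mathcal M_{N+1}=T(f_*\mathcal M_N)$. The Cartier operator commutes with the trace of a separable extension, so $\varepsilon\circ T=\tr\circ\,\varepsilon$. Since the trace is surjective, $\varepsilon(\mathcal M_N)=\OO_X$ for all $N$.

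By Fujita's vanishing theorem \cite{F83}, there is an $m$ such that $\mathcal M(mH+L)$ has no higher cohomology for any nef Cartier divisor $L$. As $(f^N)^*H-\rho^NH$ is ample, $f^N_*\mathcal M\otimes\OO_X((n+1)H)$ is $0$-regular for large $N$. So $\mathcal M_N((n+1)H)$ is globally generated for large $N$. Its spaces of global sections are finite-dimensional and decrease with $N$. Thus the chain stabilizes, and we let $\mathcal N$ be its stable value.
\end{proof}

\begin{lemma}\label{lem:BK}
Suppose $\varepsilon(\sigma)=1$. Then for every valuation $v$ of $K$ there is a frame $x$ with $v(\sigma\omega_x^r)\le0$.
\end{lemma}

\begin{proof}
Over a cyclic extension $L/K$ of degree dividing $r$, we can write $\sigma=\omega^{-r}$ with $\omega\in\omega_L$. Then $\mathsf C^e\omega=\omega$. So $\mathsf C$ is a $p^{-1}$-linear bijection of the finite-dimensional $k$-span of the $\mathsf C^j\omega$, and this span has a basis of $\mathsf C$-fixed forms. By the theorem of Bloch, Gabber and Kato \cite[Theorem 2.1]{BK86}, a $\mathsf C$-fixed $n$-form is a sum of forms $\dlog y_1\wedge\dots\wedge\dlog y_n$ with $y_j\in L^*$.

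Extend $v$ to a valuation $w$ of $L$. Since $L/K$ is tame, Lemma \ref{lem:tame}(1) shows that $\omega$ is an $\OO_w$-linear combination of forms $\omega_x$, with $x$ a frame of $K$. One of them satisfies $w(\omega_x/\omega)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Fpure}]
By Theorem \ref{thm:criterion} and Lemma \ref{lem:bad}, it suffices to rule out a bad weight $u$. For a weight $w$ whose center has generic point $\xi$, put
\[
\varphi(w)=\min\{w(G_\sigma)\mid 0\ne\sigma\in\mathcal N_\xi\}.
\]
The minimum is attained on any finite set of generators of $\mathcal N_\xi$. Let $a_N\in\Gamma$ be the minimum of $\varphi$ on the $f^N$-preimages of $u$.

\textbf{Step 1.} {\it We have $a_0\ge a_1\ge a_2\ge\cdots$.}
Let $v$ be a positive weight with center $\xi$, and let $\sigma\in\mathcal N_\xi$ compute $\varphi(v)$. By Lemma \ref{lem:stable}, there is a $g$ with $\tr g=1$ and $gf^*\sigma\in(f_*\mathcal N)_\xi$. Since $\tr g=1$, some preimage $w$ of $v$ has $w(g)\le0$. This $w$ is positive by Lemma \ref{lem:preimage}(3). So \eqref{eq:Gsigma} gives $\varphi(w)\le w(G_{gf^*\sigma})\le v(G_\sigma)=\varphi(v)$.

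\textbf{Step 2.} {\it There is a frame $x$ with $0<u(D_x)\le-a_0$.}
Choose $\sigma$ in the stalk of $\mathcal N$ at the center of $u$ with $\varepsilon(\sigma)=1$, and take $x$ from Lemma \ref{lem:BK}. As $G_\sigma+D_x=\frac1r\divi(\sigma\omega_x^r)$, we get $u(D_x)\le-u(G_\sigma)\le-a_0$.

\textbf{Step 3.} {\it We have $a_N=u(G_N)$, where $\|G_N\|\to0$ and $[G_N]\to0$.}
Put $t_N=2(n+1)\rho^{-N}$, and take $H_0\in|H|$ not containing the center of $u$. The divisor $t_N(f^N)^*H_0-(n+1)H$ is ample. So for divisible $m$, the product sheaf $\mathcal N^m\subseteq\omega_K^{-rm}$ becomes globally generated after twisting by $mt_N(f^N)^*H_0$. Let $\sigma_j$ be finitely many nonzero generators, and put
\[
G'_j=\tfrac1{rm}\divi\sigma_j-\Delta\ \ge\ -t_N(f^N)^*H_0 .
\]
The $\sigma_j$ generate $\mathcal N^m$ at the center of each $f^N$-preimage $w$ of $u$, so $\varphi(w)=\min_jw(G'_j)$. By Lemma \ref{lem:preimage}(2), $a_N=u(G_N)$ for a divisor $G_N\sim_\Q-P^N(K_X+\Delta)$ with $G_N\ge-t_NH_0$. Then $\|G_N\|\le\|P^N(K_X+\Delta)\|+2t_N$, and Lemma \ref{lem:classes} applies.

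Now let $\Gamma_i$ be the smallest convex subspace containing all the $a_N$, and let $\ell$ be a functional of level $i$. By Steps 1 and 2, the sequence $\ell(a_N)$ is nonincreasing and eventually negative, and $u(D_x)\in\Gamma_i$. But $\ell(a_N)\to0$ by Step 3 and Lemma \ref{lem:bounded}(2). This is a contradiction.

For the last assertion, note that a finite morphism of degree prime to $p$ is separable and has surjective trace.
\end{proof}

\section{Wild endomorphisms of surfaces; Proof of Theorem \ref{thm:wild}}\label{sec:wild}

Fix a power $r\ge4$ of $p$. The first example has a wild quotient singularity of the kind studied by Artin \cite{A75} and Lorenzini \cite{Lo18}. The second starts from an Artin--Schreier map. Such maps were used by Nakayama \cite{N10} to construct separable endomorphisms of non-toric rational surfaces.

\begin{proof}[Proof of Theorem \ref{thm:wild}]
(1) Let $\FF_r$ act on $\PP^1\times\PP^1$ by $(x,y)\mapsto(x+a,y+a)$, with quotient $\pi\colon\PP^1\times\PP^1\to X$. The map $g(z)=z+1/(z^r-z)$ has degree $r+1$ and commutes with translation by $\FF_r$. So $g\times g$ descends to an $(r+1)$-polarized endomorphism of $X$, of degree $(r+1)^2$.

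The surface $X$ is $\Q$-factorial, and $\pi$ is \'etale away from $o=(\infty,\infty)$. We have $k(X)=k(\xi,\eta)$, where $\xi=x^r-x$ and $\eta=x-y$, and $d\xi\wedge d\eta=dx\wedge dy$. Put $B=-\divi(d\xi\wedge d\eta)$ on $X$. Then $\pi^*B$ has multiplicity $4$ at $o$.

The leading forms $x^r$ and $x-y$ are algebraically independent. So $\ord_o$ restricts to the monomial valuation $\ord_E$ in $\xi,\eta$ with $\ord_E\xi=-r$ and $\ord_E\eta=-1$. The form $\dlog\xi\wedge\dlog\eta$ has a simple pole along $E$. Hence $A(E,B)=\ord_E(\xi\eta)=-r-1$, and
\[
A(E,0)=A(E,B)+4=3-r<0 .
\]
Thus $X$ is not lc. Being $\Q$-factorial, it is not of Calabi-Yau type.

(2) Consider the separable endomorphism
\[
f[x:y:z]=[x^r+xz^{r-1}:y^r+yz^{r-1}:z^r]
\]
of $\PP^2$. It commutes with $\mathrm{GL}_2(\FF_r)$, acting on $x,y$. The line $L=\{z=0\}$ satisfies $f^*L=rL$.

We use the following remark. Let $o$ be a point of a smooth surface with $f^{-1}(o)=\{o\}$, and suppose that local coordinates at $o$ pull back to functions of order $r$ with coprime initial forms. Then $f$ lifts to a finite endomorphism of the blowup at $o$, which pulls the exceptional curve back to $r$ times itself.

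At $[1:0:0]$ the initial forms are $y^r+yz^{r-1}$ and $z^r$. So the remark applies at the $r+1$ points of $L(\FF_r)$. Blow them up, and call the exceptional curves $E_j$. Next blow up the points $L\cap E_j$, with exceptional curves $F_j$, and then the points $E_j\cap F_j$. Here we keep the same names for strict transforms. Each of these points is the only intersection point of two transversal curves $C$ with $f^*C=rC$, so the remark applies again. We obtain a smooth surface $X$ with a separable endomorphism acting as multiplication by $r$ on $\Pic(X)$. This endomorphism is polarized.

On $X$ we have $L^2=-2r-1$, $F_j^2=-2$ and $L\cdot F_j=1$. Suppose $B\ge0$ and $K_X+B\equiv0$. Let $a$ and $b_j$ be the coefficients of $L$ and $F_j$ in $B$. From $B\cdot F_j=0$ we get $2b_j\ge a$. From $B\cdot L=L^2+2$ we get
\[
1-2r\ \ge\ -a(2r+1)+\sum b_j\ \ge\ -\frac{3r+1}{2}\,a .
\]
Hence $a\ge(4r-2)/(3r+1)>1$, and $(X,B)$ is not lc. So $X$ is not of Calabi-Yau type.
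\end{proof}

\begin{thebibliography}{99}

\bibitem{A75}
M. Artin, Wildly ramified $\mathbb Z/2$ actions in dimension two, Proc. Amer. Math. Soc. {\bf 52} (1975), 60--64.

\bibitem{BK86}
S. Bloch and K. Kato, $p$-adic \'etale cohomology, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 63} (1986), 107--152.

\bibitem{BJ20}
H. Blum and M. Jonsson, Thresholds, valuations, and K-stability, Adv. Math. {\bf 365} (2020), Paper No. 107062.

\bibitem{BG17}
A. Broustet and Y. Gongyo, Remarks on log Calabi-Yau structure of varieties admitting polarized endomorphisms, Taiwanese J. Math. {\bf 21} (2017), no.~3, 569--582.

\bibitem{BH14}
A. Broustet and A. H\"oring, Singularities of varieties admitting an endomorphism, Math. Ann. {\bf 360} (2014), 439--456.

\bibitem{CMZ20}
P. Cascini, S. Meng and D.-Q. Zhang, Polarized endomorphisms of normal projective threefolds in arbitrary characteristic, Math. Ann. {\bf 378} (2020), 637--665.

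\bibitem{CZ25}
W. Chang and D.-Q. Zhang, Log Calabi-Yau structure of algebraic varieties admitting a polarized endomorphism, arXiv:2509.17927.

\bibitem{dJ96}
A.~J. de Jong, Smoothness, semi-stability and alterations, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 83} (1996), 51--93.

\bibitem{EP05}
A.~J. Engler and A. Prestel, {\it Valued fields}, Springer, Berlin, 2005.

\bibitem{F83}
T. Fujita, Vanishing theorems for semipositive line bundles, in: Algebraic geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math. 1016, Springer, 1983, 519--528.

\bibitem{GR03}
O. Gabber and L. Ramero, {\it Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem{KS10}
M. Kerz and A. Schmidt, On different notions of tameness in arithmetic geometry, Math. Ann. {\bf 346} (2010), 641--668.

\bibitem{L59}
S. Lang, {\it Abelian varieties}, Interscience, New York, 1959.

\bibitem{Lo18}
D. Lorenzini, Wild quotients of products of curves, Eur. J. Math. {\bf 4} (2018), 525--554.

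\bibitem{M23}
S. Meng, Log Calabi-Yau structure of projective threefolds admitting polarized endomorphisms, Int. Math. Res. Not. IMRN {\bf 2023}, no.~24, 21272--21289.

\bibitem{N10}
N. Nakayama, Separable endomorphisms of surfaces in positive characteristic, in: Algebraic geometry in East Asia (Seoul, 2008), Adv. Stud. Pure Math. 60, 2010, 301--330.

\bibitem{R70}
M. Raynaud, {\it Anneaux locaux hens\'eliens}, Lecture Notes in Math. 169, Springer, 1970.

\bibitem{SS10}
K. Schwede and K.~E. Smith, Globally $F$-regular and log Fano varieties, Adv. Math. {\bf 224} (2010), 863--894.

\bibitem{ST14}
K. Schwede and K. Tucker, On the behavior of test ideals under finite morphisms, J. Algebraic Geom. {\bf 23} (2014), 399--443.

\bibitem{T17}
H. Tanaka, Semiample perturbations for log canonical varieties over an $F$-finite field containing an infinite perfect field, Internat. J. Math. {\bf 28} (2017), no.~5, 1750030.

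\bibitem{Te16}
M. Temkin, Metrization of differential pluriforms on Berkovich analytic spaces, in: Nonarchimedean and tropical geometry, Simons Symp., Springer, 2016, 195--285.

\bibitem{Y21}
S. Yoshikawa, Structure of Fano fibrations of varieties admitting an int-amplified endomorphism, Adv. Math. {\bf 391} (2021), Paper No. 107964.

\bibitem{Y26}
S. Yoshikawa, Construction of log Calabi--Yau boundaries from int-amplified endomorphisms, arXiv:2610.09437.

\end{thebibliography}
\end{document}
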